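\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Bc}{\mathbf{c}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\sh}{\sigma_{\rm hex}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\medskip\noindent{\sl Proof}. \ }
\newcommand{\qed}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Optimality of the hexagonal array for the effective conductivity of densely packed circular inclusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a plane conductor containing non-overlapping equal disks of conductivity $k$, and ask which arrangement of a given area fraction has the extreme effective conductivity. We prove that the hexagonal array is the unique minimizer when $k$ is large, and the unique maximizer when $k$ is small, for every area fraction in a fixed interval below close packing. The inequality is exact and comes with a stability estimate. It holds for any number of disks per cell and for stationary random packings. The proof rests on a description of the field between adjacent disks by the Lerch transcendent, uniform in the gap and in $k$. We also find the asymptotics of the extreme value.
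\end{abstract}

\section{Introduction}
We consider how equal, highly conducting disks should be placed in a plane so that the mixture conducts as badly as possible. A \emph{packing} is a nonempty set $X\subset\RR^2=\mathbb C$ whose points are at mutual distances at least $2$. Until section 5, $X$ is invariant under a lattice $\Lambda$ and has $N$ points in the cell $Y=\RR^2/\Lambda$. Both $\Lambda$ and $N$ are arbitrary. Let $\sigma$ equal $k$ in the unit disks centered on $X$, and $1$ elsewhere. The effective conductivity is the symmetric matrix $\sigma^*=\sigma^*(X,k)$ given by
\begin{equation}\label{eff}
e\cdot\sigma^*e=\min_{\phi\in H^1(Y)}\frac1{|Y|}\int_Y\sigma|e+\nabla\phi|^2,\qquad e\in\RR^2 .
\end{equation}
The matrices $\sigma^*(X,0)$ and $\sigma^*(X,\infty)^{-1}$ are defined as monotone limits. The area fraction of the disks is at most $\pi/(2\sqrt3)$. We take it below this value and write it as
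\begin{equation}\label{frac}
\frac{N\pi}{|Y|}=\frac{2\pi}{\sqrt3\,\ell^2},\qquad \ell=2+\ep,\quad\ep>0 .
\end{equation}
The hexagonal lattice $\ell(\mathbb Z+e^{i\pi/3}\mathbb Z)$ has the same area fraction, and its effective conductivity is a scalar $\sh=\sh(\ep,k)$. The question is whether, for $k>1$, every macroscopically isotropic packing satisfying \eqref{frac} has conductivity at least $\sh$.

The bounds of Hashin and Shtrikman \cite{HS} do not see that the inclusions are equal disks, and their lower bound stays finite for perfect conductors at close packing. Kozlov \cite{Ko} and Berlyand and Mityushev \cite{BM} showed that regular arrays are extremal in certain classes of random perturbations. Mityushev and Rylko \cite{MR} obtained the minimality of the hexagonal array when the concentration is not high. At high concentration the known results are asymptotic. Keller \cite{Ke1} found the rate $\ep^{-1/2}$ for a square array of perfect conductors, and McPhedran, Poladian and Milton \cite{MPM} extended it formally to finite $k$ by using continuous distributions of images. Berlyand and Kolpakov \cite{BK} and Berlyand and Novikov \cite{BN} justified the approximation of irregular packings of perfect conductors by resistor networks, and Mityushev \cite{Mi} studied the minimization of the network energy. An approximation cannot compare the hexagonal array with those packings whose conductivity lies within its error. As far as we know, the exact minimizer has not been determined at any area fraction just below close packing, even for $k=\infty$.

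In this paper we determine it for dense packings of high contrast. Our starting point is an idea of Lim and Yu \cite{LY}, who studied the gradient blow-up between two disks. They treated the damped series of repeated reflections as a Riemann sum for a Laplace integral. Passing from the sum to the integral changes the gradient by an amount bounded independently of the gap and of the conductivities. The singular part is then expressed by
\begin{equation}\label{L}
L(z;\beta)=-\int_0^1\frac{zt^\beta}{1+zt}\,dt=-z\,\Phi(-z,1,\beta+1),
\end{equation}
where $\Phi$ is the Lerch transcendent. We use this profile to measure how much energy is released when one gap of the array changes its width.

To state the results, put
\begin{equation}\label{G}
\delta=\sqrt\ep+\min(k,1/k),\qquad G(t)=\frac{t^2}{\delta(\delta^2+|t|)} .
\end{equation}
Let $r_j(\Bc)$ be the distance from $\Bc\in X$ to its $j$-th nearest neighbor in $X$, and define
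$$
\Dcal(X)=\frac1N\sum_{\Bc\in X/\Lambda}\ \sum_{j=1}^6G\bigl(\min\{|r_j(\Bc)-\ell|,1\}\bigr).
$$
If $\Dcal(X)=0$, then $\ell$ is the least distance in $X$ and every point has six neighbors at that distance. These form a regular hexagon. Thus $\Dcal(X)$ vanishes exactly when $X$ is congruent to the hexagonal lattice.

\begin{theorem}\label{thm1}
There are absolute constants $\delta_0,c_0>0$ with the following property. If $0\le k<1$ and $\delta\le\delta_0$, then every periodic packing of area fraction \eqref{frac} satisfies
\begin{equation}\label{main1}
\tfrac12\tr\sigma^*(X,k)\le\sh(\ep,k)-c_0\Dcal(X).
\end{equation}
In particular, the hexagonal array is the only maximizer of $\tr\sigma^*$, up to rigid motions.
\end{theorem}
\pf
For $k>0$, \eqref{eff} gives $|Y|\tr\sigma^*\le\int_Y\sigma|\nabla V|^2$ for every Lipschitz map $V:\RR^2\to\RR^2$ such that $V(z)-z$ is periodic. Take the map of Proposition \ref{global}. The case $k=0$ follows by letting $k\to0$.
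\qed

\begin{theorem}\label{thm2}
If $1<k\le\infty$ and $\delta\le\delta_0$, then every periodic packing of area fraction \eqref{frac} satisfies
\begin{equation}\label{main2}
\tfrac12\tr\bigl(\sigma^*(X,k)^{-1}\bigr)\le\sh(\ep,k)^{-1}-c_0\Dcal(X).
\end{equation}
Hence the harmonic, geometric and arithmetic means of the eigenvalues of $\sigma^*$ are all strictly larger than $\sh$, unless $X$ is the hexagonal array.
\end{theorem}
\pf
The reciprocity theorem \cite{Ke2,Me} states that $\sigma^*(X,k)^{-1}=J^T\sigma^*(X,1/k)J$, where $J$ is the rotation by $\pi/2$. Apply Theorem \ref{thm1} with $1/k$ in place of $k$.
\qed

The extreme value has the following form, in which $\psi$ is the digamma function and $\gamma$ is Euler's constant. It is the hexagonal counterpart of the formal result of \cite{MPM} for the square array.

\begin{theorem}\label{thm3}
Let $0\le k<1$. As $\delta\to0$, with no relation assumed between $\ep$ and $k$,
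$$
\sh(\ep,k)=\frac1{\sh(\ep,1/k)}
=\frac1{\sqrt3\,\pi}\left\{\sqrt\ep+2k\left[\ln\sqrt{\frac3\ep}-\gamma-\psi\Bigl(1+\frac k{\sqrt\ep}\Bigr)\right]\right\}+o(\delta).
$$
\end{theorem}

The inequalities \eqref{main1} and \eqref{main2} contain no error term, and $\delta_0$ does not depend on $N$. The competitors may therefore have touching disks, vacancies, dislocations and grain boundaries. We do not compute $\delta_0$. Our method does not reach moderate contrast or intermediate area fractions, and we leave the question open there.

The mechanism is as follows, for small $k$. To first order, both the energy and the occupied area are linear in the changes $\eta$ of the gaps, so all nearly hexagonal packings of the same density tie. The Lerch profile shows that the field along a gap has size $1/\delta$ and falls off over a length $\delta$. For this reason a local correction of the potential lowers the energy by a multiple of $G(\eta)$, which exceeds all the other second order terms. Also, each defect uses up area that would otherwise widen the gaps, and this costs a multiple of $1/\delta$. The division into nearly perfect triangles and defects is familiar from crystallization theorems for pair potentials, such as that of Theil \cite{Th}. Here the energy is not a sum over pairs, and it is localized by the choice of the trial map.

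Section 2 collects the facts on repeated reflections and the summation formula. In section 3 we describe the potential of the hexagonal array and prove Theorem \ref{thm3}. Section 4 constructs the trial map for an arbitrary packing, and section 5 treats random packings.

\section{Preliminary}
In sections 2--4 we assume that $0<k<1$ and that $\delta=\sqrt\ep+k$ is small. The positive constants $c,C$, and those implied by $O(\cdot)$, are absolute.

\subsection{Repeated reflections}
Define $a,b,\alpha,\tau,\lambda,\beta>0$ by
$$
b=\frac\ell2=\cosh a,\quad\alpha=\sinh a,\quad\tau=\frac{1-k}{1+k}=e^{-\lambda},\quad\beta=\frac\lambda{2a}.
$$
Then
\begin{equation}\label{par}
a=\sqrt\ep\,(1+O(\ep)),\quad\alpha=\sqrt\ep\,(1+O(\ep)),\quad\lambda=2k(1+O(k^2)).
\end{equation}
Let $B_1$ and $B_2$ be the unit disks centered at $0$ and $\ell$, and let $R_1,R_2$ be the inversions in their boundaries. Following $R_2$ by the reflection in the line $x=b$ gives
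$$
S(z)=\ell-\overline{R_2(z)}=\frac1{\ell-z},\qquad z=x+iy .
$$
The fixed points $e^{\pm a}$ of $S$ are the poles of the bipolar coordinates of the two disks. Put $p=e^{-a}$. Since $S$ maps $\overline{B_1}$ into itself and $|S'|\le1$ there, it maps
$$
K=\{|z|\le1,\ |z-p|\le1/4\}
$$
into itself. We denote its $m$-th iterate by $S_m$. For $z\in K$ we write
$$
w=b-z,\quad r=a+|w|,\quad d_t=\cosh at+\frac w\alpha\sinh at,\quad s(t)=\alpha\coth at .
$$
Because $\Re w\ge0$, we have
\begin{equation}\label{dt}
|d_t|\ge\max\bigl(\cosh at,\tfrac12|w|t\bigr)\ge\frac{1+rt}4,\qquad
\frac12\Bigl(a+\frac1t\Bigr)\le s(t)\le2\Bigl(a+\frac1t\Bigr).
\end{equation}

\begin{lemma}\label{iter}
For $z\in K$, $m\ge0$ and $j=1,2,3$,
$$
S_m'(z)=d_m^{-2},\qquad|S_m(z)-p|\le\frac{Cr}{1+mr},\qquad|S_m^{(j)}(z)|\le\frac{C(1+m)^{j-1}}{(1+mr)^{j+1}} .
$$
\end{lemma}
\pf
We have $d_{-1}=z$, $d_0=1$ and $d_{m+1}=\ell d_m-d_{m-1}$. Hence $S_m=d_{m-1}/d_m$, and this fraction has determinant one. At $z=p$ we have $d_m=e^{ma}$. It follows that $S_m'=d_m^{-2}$ and $S_m(z)-p=e^{-ma}(z-p)/d_m$, where $|z-p|\le Cr$. For $m\ge1$, differentiation gives $S_m^{(j)}=j!\,d_m^{-2}(w+s(m))^{1-j}$, and $|w+s(m)|\ge c(r+1/m)$. The bounds now follow from \eqref{dt}.
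\qed

\subsection{The singular function}
Let $\nu$ be the image of the probability measure $\lambda e^{-\lambda t}dt$ on $(0,\infty)$ under $t\mapsto s(t)$. With $\xi=e^{-2at}$, it is also the image of $\beta\xi^{\beta-1}d\xi$ on $(0,1)$ under $s=\alpha(1+\xi)/(1-\xi)$. Define
\begin{equation}\label{Q}
Q(w)=\int\frac{d\nu(s)}{w+s},\qquad\Re w\ge0 .
\end{equation}
Differentiating \eqref{L} and integrating by parts, one finds $Q(w)=\frac d{dw}L\bigl(\frac{\alpha-w}{\alpha+w};\beta\bigr)$. So $Q$ is the singular field of \cite{LY}, written as the field of a positive distribution of images. We shall use only the form \eqref{Q}.

\begin{lemma}\label{mom}
We have $\int s^{1/2}d\nu\le C\delta^{1/2}$ and $\int s^{-2}d\nu\le C\delta^{-2}$. Moreover $\nu([c\delta,C\delta])\ge1/2$, and
$$
|Q(w)|\le\frac C{\delta+|w|},\qquad|Q'(w)|\le\frac C{(\delta+|w|)^2}\qquad\mbox{for }\Re w\ge0 .
$$
\end{lemma}
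\pf
By \eqref{dt}, the two moments are at most $C(a^{1/2}+\lambda^{1/2})$ and $C\min(a^{-2},\lambda^{-2})$, and $a+\lambda$ is comparable to $\delta$. The third claim follows by Chebyshev's inequality, and the last two follow from $|w+s|\ge\max(|w|,s)$.
\qed

\subsection{From the sum to the integral}
The next lemma is the summation formula of \cite{LY} in our variables.

\begin{lemma}\label{sum}
For $z\in K$ we have $\sum_{m\ge0}\tau^mS_m'(z)=Q(b-z)+O(1)$.
\end{lemma}
\pf
The terms are the values of $f(t)=e^{-\lambda t}d_t^{-2}$ at the integers. Since $|\p_td_t|\le r\cosh at\le r|d_t|$,
$$
\Bigl|\sum_{m\ge0}f(m)-\int_0^\infty f\,dt\Bigr|\le\int_0^\infty|f'|\,dt\le\int_0^\infty\Bigl(\lambda e^{-\lambda t}+\frac{32r}{(1+rt)^2}\Bigr)dt\le C .
$$
Also $d_t^{-2}=\frac\alpha a\frac d{dt}(w+s(t))^{-1}$. An integration by parts gives $\int_0^\infty f\,dt=\frac\alpha aQ(w)=Q(w)+O(\ep/\delta)$.
\qed

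\section{The potential of the hexagonal array}
\subsection{Expansion in terms of reflections}
For the hexagonal lattice, let $U=(u_1,u_2)$ be the solution of $\nabla\cdot\sigma\nabla U=0$ with $U(z)-z$ periodic and $U(0)=0$. By uniqueness, $U$ commutes with all isometries preserving the lattice. In particular it maps each mirror line into itself. So $u_1=x$ on the lines $x\in b\mathbb Z$, and $u_2=y$ on the lines $y\in\sqrt3\,b\mathbb Z$. The maximum principle in the strips between these lines gives $|U(z)-z|\le C$.

Put $h=b/\sqrt3$, and let $T_0$ be the triangle with vertices $(0,0)$, $(b,0)$, $(b,h)$. Its sides lie on mirror lines and its reflected copies tile the plane. Thus $U$ fixes its vertices, and
\begin{equation}\label{E}
E_1+E_2=2\sh|T_0|,\qquad E_j:=\int_{T_0}\sigma|\nabla u_j|^2 .
\end{equation}
With respect to the line $x=b$, the function $u_2$ is even and $u_1-b$ is odd.

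\begin{prop}\label{field}
There is a real number $c_*=O(1)$ such that, in each of $T_0\cap B_1$ and $T_0\setminus\overline{B_1}$,
\begin{gather}
|\nabla^ju_1|\le C,\qquad|\nabla^ju_2|\le C(\delta+|b-z|)^{-j},\qquad j=1,2,3,\label{der}\\
\p_yu_2=c_*\Re Q(b-z)+O(1).\label{prof}
\end{gather}
\end{prop}
For two isolated disks, higher derivative bounds of this kind are due to Dong and Li \cite{DL} and to Ji and Kang \cite{JK}.

\pf
Let $u$ be $u_1$ or $u_2$. Let $I_iu$ equal $u$ in $B_i$ and $u\circ R_i$ outside. Across $\p B_i$, the normal derivatives of $I_iu$ and of $u$ jump by $-2$ and $k-1$ times the interior normal derivative of $u$, respectively. The disk $|z-b|<1/2$ meets no third inclusion. Therefore
\begin{equation}\label{H}
u-\frac{1-k}2(I_1u+I_2u)
\end{equation}
is harmonic and bounded by $C$ in this disk. By symmetry, $u_2\circ R_2=u_2\circ S$ and $u_1\circ R_2=\ell-u_1\circ S$. Restricting \eqref{H} to $K$, we obtain
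\begin{equation}\label{fe}
u_1=-\tau\,u_1\circ S+\Re H_1,\qquad u_2=\tau\,u_2\circ S+\Im H_2 ,
\end{equation}
where $H_1,H_2$ are holomorphic near $K$, and each of their derivatives is uniformly bounded on $K$. Since $u_2$ is odd in $y$, the number $c_*:=H_2'(p)$ is real.

Iterating the second equation gives $u_2=\Im\sum_{m\ge0}\tau^mH_2\circ S_m$ in $K$. By Lemma \ref{iter} and the chain rule,
$$
|\nabla^ju_2|\le C\sum_{m\ge0}\tau^m\frac{(1+m)^{j-1}}{(1+mr)^{j+1}}\le C\min(\lambda^{-j},r^{-j})\le C(\delta+|w|)^{-j}.
$$
In $\p_yu_2=\Re\sum\tau^mH_2'(S_m)S_m'$, replacing $H_2'(S_m)$ by $c_*$ makes an error of at most $C\sum r(1+mr)^{-3}\le C$. So Lemma \ref{sum} proves \eqref{prof} in $K$.

For $u_1$, choose a polynomial $P$ of degree at most four in $z-p$ such that $\tilde H=H_1-P-\tau P\circ S$ vanishes to fifth order at $p$. The equations for its coefficients are triangular, with bounded entries and with diagonal $1+\tau e^{-2na}\ge1$, $0\le n\le4$. Thus the coefficients are bounded. Now \eqref{fe} gives
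$$
u_1=\Re P+\Re\sum_{m\ge0}(-\tau)^m\tilde H\circ S_m .
$$
Lemma \ref{iter} implies $|\tilde H^{(n)}(S_m)|\le C(1+m)^{n-5}$ for $n\le3$, and then $|(\tilde H\circ S_m)^{(j)}|\le C(1+m)^{j-5}$. This is summable for $j\le3$, so \eqref{der} holds in $K$.

Next let $z\in T_0\setminus\overline{B_1}$ with $|w|=|b-z|\le1/10$. Then $R_1(z)$ and $S(z)$ lie in $K$. Both maps are uniformly bi-Lipschitz in this region and send $b$ to $1/b=b+O(\ep)$. So \eqref{H} transfers \eqref{der} from $K$ to $z$. The point $z'=z/|z|$ satisfies $|z-z'|\le C(\delta+|w|)^2$. By \eqref{der} and Lemma \ref{mom}, both $\p_yu_2$ and $Q(b-\cdot)$ change by $O(1)$ between $z$ and $z'$. At $z'$ the jump of $\nabla u_2$ is normal to the circle, so the jump of $\p_yu_2$ is at most $Cy/(\delta+|w|)\le C$. This proves \eqref{prof} at $z$.

The rest of $T_0$, where $|b-z|\ge1/10$, is at distance at least $c$ from all inclusions other than $B_1$. In a fixed neighborhood of it, $u-\frac{1-k}2I_1u$ is harmonic and bounded, and it equals $\frac{1+k}2u$ in $B_1$. This bounds the derivatives of $u$ inside $B_1$, and then outside by reflection and interior estimates. Since $Q$ is bounded there, the proof is complete.
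\qed

\subsection{The size of the singular term}
The current $\sigma\nabla u_2$ is divergence free, so it has the same mean flux through every horizontal line. Hence
\begin{equation}\label{flux}
b\,\sh=k\int_0^1\p_yu_2(x,0)\,dx+\int_1^b\p_yu_2(x,0)\,dx .
\end{equation}
We write $g(y)=\p_yu_2(b,y)$, $0\le y\le h$, for the field along the middle of the gap.

\begin{lemma}\label{cstar}
We have $\sh\le C\delta\ln(1/\delta)$ and $c_*=\dfrac2{\sqrt3\,\pi}+O(\delta^{1/5})$.
\end{lemma}
\pf
The first claim follows from \eqref{flux} and \eqref{der}. The disk of radius $cy^2$ about $(b,y)$ meets no inclusion, and the energy of $u_2$ in it is at most $C\sh$. So $|g(y)|\le C\sh^{1/2}y^{-2}$ by the mean value property. We use this for $y>\rho:=\delta^{1/4}$, and \eqref{prof} for $y<\rho$. This gives
$$
h=\int_0^hg\,dy=c_*\int\arctan\frac\rho s\,d\nu(s)+O(\rho)+O(\sh^{1/2}/\rho).
$$
By Lemma \ref{mom} the last integral is $\pi/2+O((\delta/\rho)^{1/2})$, and $h=1/\sqrt3+O(\ep)$.
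\qed

Fix a smooth function $\omega:\RR\to[0,1]$ equal to $1$ on $(-\infty,1/8]$ and to $0$ on $[1/4,\infty)$. Fix also a nonzero $\varphi\in C_c^\infty(1,2)$ with $\varphi\ge0$, and put $\varphi_\delta(y)=\varphi(y/\delta)$.

\begin{cor}\label{gap}
We have
$$
\int_0^hg\,\varphi_\delta'\,dy\ge\frac c\delta,\qquad\frac c\delta\le\int_0^h\omega g^2dy\le\frac C\delta .
$$
\end{cor}
\pf
Since $\Re Q(iy)=\int s(s^2+y^2)^{-1}d\nu$, formula \eqref{prof} and an integration by parts give
$$
\int g\,\varphi_\delta'\,dy=c_*\iint\frac{2sy}{(s^2+y^2)^2}\,\varphi_\delta(y)\,d\nu(s)\,dy+O(1).
$$
The integrand is nonnegative, $\nu([c\delta,C\delta])\ge1/2$ and $c_*\ge c$. This proves the first inequality. The second follows from it by the Cauchy--Schwarz inequality, and the third follows from \eqref{der}.
\qed

\subsection{Proof of Theorem \ref{thm3}}
The estimates below are uniform in $k$, so we may assume $k>0$. As $\delta\to0$, Lemma \ref{cstar} shows that $\nabla U$ tends to zero in $L^2(T_0\setminus B_1)$. By \eqref{der} the convergence is uniform away from the point $b$. Since $U$ fixes $(b,h)$, it follows that $U(e^{i\theta})\to(1,1/\sqrt3)$ for $0<\theta\le\pi/6$.

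By symmetry, $u_2$ converges boundedly on $\p B_1$ to the step function of mean zero with jumps $\frac2{\sqrt3}\cos\frac{n\pi}3$ at the points $e^{in\pi/3}$. So, locally in $B_1$ and with all derivatives,
$$
u_2\to-\frac2{\sqrt3\,\pi}\,\Im\sum_{n=0}^5\cos\frac{n\pi}3\,\log(1-ze^{-in\pi/3}).
$$
Also $Q(b-x)\to1/(1-x)$ for $0<x<1$. Thanks to \eqref{prof}, dominated convergence applies and gives
$$
\int_0^1\bigl[\p_yu_2(x,0)-c_*Q(b-x)\bigr]dx\to-\frac2{\sqrt3\,\pi}\sum_{n=1}^5\cos\frac{n\pi}3\,\ln|1-e^{-in\pi/3}|=\frac{2\ln(2\sqrt3)}{\sqrt3\,\pi}.
$$
By Lemma \ref{mom} and \eqref{prof},
$$
\int_0^1Q(b-x)\,dx=\int\ln\frac{s+b}{s+\ep/2}\,d\nu=-\int\ln s\,d\nu+o(1),
$$
and the last integral in \eqref{flux} is $\frac\ep2c_*Q(0)+O(\ep)$. Therefore
\begin{equation}\label{br}
b\,\sh=c_*\Bigl[k\ln(2\sqrt3)-k\int\ln s\,d\nu+\frac\ep2Q(0)\Bigr]+o(\delta).
\end{equation}
Put $I=\int_0^1\xi^\beta(1+\xi)^{-1}d\xi$. In the variable $\xi$ we compute
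$$
\int\ln s\,d\nu=\ln(2\alpha)-I+\gamma+\psi(1+\beta),\qquad Q(0)=\frac{1-2\beta I}\alpha .
$$
By \eqref{par}, $\beta=k\ep^{-1/2}(1+O(\delta^2))$. Hence the two terms containing $I$ cancel in \eqref{br} up to $O(\delta^3)$, and $\psi(1+\beta)=\psi(1+k/\sqrt\ep)+O(\delta^2)$. Finally, by Lemma \ref{cstar} the bracket is $O(\delta\ln(1/\delta))$, so $c_*/b$ may be replaced by $2/(\sqrt3\,\pi)$ with an error $o(\delta)$. This is the stated formula.
\qed

\section{Energy estimates for an arbitrary packing}
We transplant $U$ to a given packing, one right triangle at a time. In Lemmas \ref{wall} and \ref{right}, $\sigma$ equals $k$ in $B_1$ and $1$ everywhere else.

\subsection{Changing the width of a gap}
For small $\eta\ge-\ep/2$, let
$$
T_\eta=\{(x,y):\ 0\le y\le x/\sqrt3,\ x\le b+\eta\,\omega(y)\}.
$$
This is $T_0$ with the lower part of its right side moved by $\eta$. That side does not enter $B_1$, because $b+\eta\ge1$.

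\begin{lemma}\label{wall}
There are Lipschitz functions $v_1,v_2$ on $T_\eta$ with the following properties.
\begin{itemize}
\item[(i)] $(v_1,v_2)=U$ on the hypotenuse, $v_1=b$ on the right side, and $v_2=0$ on the base. Also $|\nabla v_1|\le C$.
\item[(ii)] In the sector $\arg z\ge1/10$ we have $|\nabla v_j|\le C$ on $T_\eta$, and $|\nabla v_j-\nabla u_j|\le C|\eta|$ on $T_\eta\cap T_0$.
\item[(iii)] There are numbers $|\mu_1|\le C$ and $c/\delta\le\mu_2\le C/\delta$, independent of $\eta$, such that
$$
\int_{T_\eta}\sigma|\nabla v_1|^2\le E_1+\mu_1\eta+C\eta^2,\qquad
\int_{T_\eta}\sigma|\nabla v_2|^2\le E_2+\mu_2\eta-cG(\eta).
$$
\end{itemize}
\end{lemma}
\pf
Put $g_1(y)=\p_xu_1(b,y)$. For $x>b$ we redefine
$$
u_1=b+(x-b)g_1(y),\qquad u_2=u_2(b,y).
$$
Let $q(y)=u_1(b+\eta\omega(y),y)-b$. By \eqref{der} and Taylor's formula, $q=\eta\omega g_1+O(\eta^2)$ in $C^1$, for either sign of $\eta$. On $T_0\cup T_\eta$ define
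$$
v_1=u_1-\omega(b-x)q(y),\qquad v_2=u_2-t\chi,\qquad\chi=\varphi_\delta(y)\,\omega\Bigl(\frac{b-x}\delta\Bigr),
$$
where $|t|\le1$ will be chosen as a function of $\eta$. Properties (i) and (ii) follow from the supports of the corrections and from \eqref{der}.

An integral over $T_\eta$ is the integral over $T_0$ plus the signed integral $\int dy\int_b^{b+\eta\omega(y)}dx$ over a strip. In this strip $\sigma=1$ and $\chi=\varphi_\delta(y)$. There $\nabla v_1=(g_1,0)+O(\eta)$, so
$$
\int_{T_\eta}\sigma|\nabla v_1|^2=E_1+\eta\Bigl[\int\omega g_1^2\,dy-2\int_{T_0}\sigma\nabla u_1\cdot\nabla\bigl(\omega(b-x)\omega(y)g_1(y)\bigr)\Bigr]+O(\eta^2).
$$
The bracket is $\mu_1$.

The function $\chi$ vanishes on the base and the hypotenuse of $T_0$, and $\p_xu_2=0$ on its right side. Hence $\int_{T_0}\sigma\nabla u_2\cdot\nabla\chi=0$. We have $|\nabla\chi|\le C/\delta$. The support of $\chi$ has area $O(\delta^2)$ in $T_0$, and area $O(\delta^3)$ in $T_0\setminus B_1$. Thus
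$$
\int_{T_0}\sigma|\nabla v_2|^2\le E_2+Ct^2(k+\delta)\le E_2+Ct^2\delta .
$$
If $\eta\ge0$, the strip contributes exactly $\eta\int\omega(g-t\varphi_\delta')^2dy$. If $\eta<0$, then $|\eta|\le\delta^2$, and by \eqref{der} the same expression is correct up to
$$
C\eta^2\int_0^h(\delta+y)^{-3}dy\le C\eta^2\delta^{-2}\le C\delta\,G(\eta).
$$
With $\mu_2=\int\omega g^2dy$, we obtain in both cases
$$
\int_{T_\eta}\sigma|\nabla v_2|^2\le E_2+\mu_2\eta-2t\eta\int g\,\varphi_\delta'\,dy+Ct^2\,\frac{\delta^2+|\eta|}\delta+C\delta\,G(\eta).
$$
Take $t=t_0\eta/(\delta^2+|\eta|)$ with a small absolute constant $t_0>0$. By Corollary \ref{gap}, the last three terms add up to at most $(-2ct_0+Ct_0^2+C\delta)G(\eta)$. This proves (iii).
\qed

\subsection{Nearly equilateral triangles}
\begin{lemma}\label{right}
Let $\eta\ge-\ep/2$ and $\zeta$ be small, and let $T$ be the triangle with vertices $(0,0)$, $(b+\eta,0)$, $(b+\eta,h+\zeta)$. There is a Lipschitz map $V:T\to\RR^2$ which fixes the vertices, maps each side into the line containing it, and satisfies
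$$
\int_T\sigma|\nabla V|^2\le2\sh|T_0|+\mu'\eta+\mu''\zeta-cG(\eta)+\frac C\delta(\eta^2+\zeta^2).
$$
Here $c/\delta\le\mu'\le C/\delta$ and $|\mu''|\le C$ are independent of $\eta$ and $\zeta$. In terms of arc length from the origin, the restriction of $V$ to the base depends only on the length of the base, and the same is true for the hypotenuse. The restriction to the base has Lipschitz constant at most $C$.
\end{lemma}
\pf
In polar coordinates, $T_\eta=\{0\le\theta\le\pi/6,\ \rho\le\rho_\eta(\theta)\}$, where $\rho_\eta(\theta)$ is smooth in $(\eta,\theta)$. Let $\vartheta$ be the angle of $T$ at the origin. Define $F:T_\eta\to T$, $(\rho,\theta)\mapsto(\rho',\theta')$, as follows. We set
$$
\theta'=\theta+(\vartheta-\pi/6)(1-\omega(\theta)),
$$
we let $\rho'=\rho$ for $\rho\le1$, and we map $[1,\rho_\eta(\theta)]$ affinely onto $[1,(b+\eta)/\cos\theta']$.

The map $F$ preserves $\sigma$ and is the identity for $\theta\le1/10$. For $\theta\ge1/10$ both intervals have length at least $c$. So $F$ is bi-Lipschitz, and
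$$
M:=|\det DF|\,(DF^TDF)^{-1}=\mathrm{Id}+\eta M_1+\zeta M_2+O(\eta^2+\zeta^2),
$$
where the bounded matrix fields $M_1,M_2$ do not depend on $\eta,\zeta$, and $M=\mathrm{Id}$ for $\theta\le1/10$. The sets $T_\eta$ and $T_0$ differ by an area $O(\eta)$. Hence Lemma \ref{wall}(ii) gives
$$
\int_T\sigma|\nabla(v_j\circ F^{-1})|^2=\int_{T_\eta}\sigma|\nabla v_j|^2+\int_{T_0}\sigma(\eta M_1+\zeta M_2)\nabla u_j\cdot\nabla u_j+O(\eta^2+\zeta^2).
$$
The second term on the right is a linear form in $(\eta,\zeta)$ with bounded coefficients. Put
$$
V=\Bigl(\frac{b+\eta}b\,v_1,\ \frac{h+\zeta}h\,v_2\Bigr)\circ F^{-1}.
$$
Multiplying the two estimates of Lemma \ref{wall}(iii) by $(1+\eta/b)^2$ and $(1+\zeta/h)^2$, and using \eqref{E}, we get the energy bound with $\mu'=\mu_2+O(1)$.

The claims on the vertices and sides follow from Lemma \ref{wall}(i). On the base, $F$ is the identity and $v_1$ depends only on $\eta$. On the hypotenuse, write $U(\rho e^{i\pi/6})=\phi(\rho)e^{i\pi/6}$, and let $l$ be the length of the hypotenuse of $T$. Then $V(\rho'e^{i\vartheta})=\frac l{2h}\phi(\rho)e^{i\vartheta}$, and the map $\rho\mapsto\rho'$ depends only on $l$.
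\qed

Let $A=6|T_0|=\sqrt3\,b^2$ be the area of the equilateral triangle of side $\ell$.

\begin{lemma}\label{tri}
There is an absolute constant $\eta_0>0$ such that the following holds for small $\delta$. Let $\Delta$ be a triangle with sides $\ell+2\eta_i\in[2,2+\eta_0]$, $i=1,2,3$, and let $\sigma$ correspond to the unit disks at its vertices. Then there is a Lipschitz map $V:\Delta\to\RR^2$ fixing the vertices, with
\begin{equation}\label{loc}
\int_\Delta\sigma|\nabla V|^2\le2\sh A+\mu(|\Delta|-A)-c\sum_{i=1}^3G(\eta_i),
\end{equation}
where $\mu\ge c/\delta$ does not depend on $\Delta$. The restriction of $V$ to a side is determined by that side alone and has Lipschitz constant at most $C$.
\end{lemma}
\pf
Join the circumcenter to the vertices and to the midpoints of the sides. This cuts $\Delta$ into three mirror pairs of right triangles, with legs $b+\eta_i$ and $h+\zeta_i$. On each of them use the map of Lemma \ref{right}, conjugated by an isometry. The two maps of a mirror pair agree on their common leg, because they send it into the mirror line. The maps also agree on the hypotenuses, since each hypotenuse is a circumradius. The assertion on the sides of $\Delta$ follows from that on the bases.

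Each $\zeta_i$ is a smooth function of $(\eta_1,\eta_2,\eta_3)$. Their sum is symmetric, and $\zeta_i=\eta_i/\sqrt3$ when the $\eta_i$ are equal. So, up to $O(\sum\eta_i^2)$,
$$
\sum\zeta_i=\frac1{\sqrt3}\sum\eta_i,\qquad|\Delta|=\sum(b+\eta_i)(h+\zeta_i)=A+2h\sum\eta_i .
$$
Adding the six estimates, we obtain \eqref{loc} with $\mu=(\mu'+\mu''/\sqrt3)/h$ and with an additional term
$$
\frac C\delta\sum\eta_i^2=C\sum(\delta^2+|\eta_i|)\,G(\eta_i).
$$
This term is absorbed by $-c\sum G(\eta_i)$ when $\eta_0$ and $\delta$ are small.
\qed

\subsection{Defects}
We fix such a small $\eta_0$. Let $X$ be a periodic packing satisfying \eqref{frac}, that is, $|Y|=2NA$. As in the proof of Thue's theorem by Chang and Wang \cite{CW}, we saturate it and use a Delaunay triangulation. Namely, we add $\Lambda$-orbits of points for as long as the result is a packing. This gives a packing $X'$ with $N'$ points per cell, such that every point of the plane is at distance less than $2$ from $X'$. No inclusions are placed at the new points.

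Take a periodic Delaunay triangulation of $X'$. Counting angles shows that it has $2N'$ triangles per cell. Their sides are at least $2$ and their circumradii are less than $2$, so all angles lie between $30^\circ$ and $120^\circ$. If $l_1,l_2$ are the two shorter sides of a triangle and $\theta$ is its largest angle, then
\begin{equation}\label{area}
|\Delta|=\tfrac12l_1l_2\sin\theta\ge\tfrac{\sqrt3}4\,l_1l_2\ge\sqrt3 .
\end{equation}
Call a triangle \emph{regular} if its vertices are in $X$ and its sides are at most $2+\eta_0$. Call it a \emph{defect} otherwise. Let $n_d$ be the number of defects per cell. All sums below are taken over one cell.

\begin{lemma}\label{count}
For small $\ep$ we have $\sum_{\rm regular}(|\Delta|-A)\le-c\,n_d$.
\end{lemma}
\pf
At most $12(N'-N)$ triangles have a vertex outside $X$. If a triangle has a side longer than $2+\eta_0$ and $\theta\le110^\circ$, then $|\Delta|\ge\sqrt3+c$. Indeed, for such $\theta$, equality holds throughout \eqref{area} only for the equilateral triangle of side $2$, and compactness applies.

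If $\theta>110^\circ$, the longest side exceeds $3.2$. The neighbor across this side is a defect, and by the Delaunay property its opposite angle is less than $70^\circ$. If its other two sides were in $[2,2.5]$, the law of cosines would make the common side shorter than $3$. So the neighbor has two sides longer than $2.5$, and its area is at least $\frac54\sqrt3$ by \eqref{area}. A triangle serves as such a neighbor at most three times. Altogether,
$$
2(N'-N)A+\sum_{\rm defects}(|\Delta|-\sqrt3)\ge c\,n_d .
$$
The sum of $|\Delta|-A$ over all triangles is $-2(N'-N)A$, and $A=\sqrt3+O(\ep)$. The lemma follows.
\qed

\begin{prop}\label{global}
For small $\delta$ there is a Lipschitz map $V:\RR^2\to\RR^2$, with $V(z)-z$ periodic, such that
$$
\frac1{|Y|}\int_Y\sigma|\nabla V|^2\le2\sh-c\,\Dcal(X).
$$
\end{prop}
\pf
Suppose two points of $X'$ are at distance $l\le2+\eta_0$. By the parallelogram law, every other point of $X'$ is at distance at least $(4-l^2/4)^{1/2}>l/2$ from their midpoint. So the two points are joined by a Delaunay edge, and the midpoint belongs to both of their Voronoi cells. By convexity, each of the six right triangles of a regular triangle lies in the Voronoi cell of its own center, and so it meets no other inclusion. We can therefore use Lemma \ref{tri} on each regular triangle. The resulting maps agree on common sides.

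On the edges which belong to no regular triangle, put $V(z)=z$. Since all angles exceed $30^\circ$, the map $V$ has Lipschitz constant at most $C$ on the boundary of each defect. Extend it to the interior with a comparable constant, keeping $V(z)-z$ periodic. As $\sigma\le1$, each defect then has energy at most $C$.

Counting the angles at the points of $X$ shows that there are at most $2N$ regular triangles. By \eqref{loc} and Lemma \ref{count},
\begin{align*}
\int_Y\sigma|\nabla V|^2&\le2\sh\cdot2NA-c\mu n_d+Cn_d-c\sum_{\rm regular}\sum_iG(\eta_i)\\
&\le2\sh|Y|-c\Bigl(\frac{n_d}\delta+\sum_{\rm regular}\sum_iG(\eta_i)\Bigr),
\end{align*}
where the last step uses $\mu\ge c/\delta$ and the smallness of $\delta$.

It remains to compare the last bracket with $N\Dcal(X)$. At most $3n_d$ centers are vertices of defects, and each contributes at most $6/\delta$ to $N\Dcal(X)$. Any other center $\Bc$ is surrounded by exactly six triangles, because their angles are close to $60^\circ$. By the first paragraph, the six edges at $\Bc$ lead to its six nearest neighbors. So the numbers $r_j(\Bc)-\ell$ are the corresponding $2\eta_i$. Since $G(2\eta)\le4G(\eta)$ and each edge has two ends, the bracket is at least $cN\Dcal(X)$. Finally $|Y|\le CN$.
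\qed

\section{Random packings}
Because the constants do not depend on the cell, periodicity can be dropped. Let $X$ be a stationary ergodic random packing with area fraction $2\pi/(\sqrt3\,\ell^2)$, $\ell=2+\ep>2$, and let $\sigma^*$ be its homogenized conductivity. Define $\Dcal(X)$ as before, with the average over a cell replaced by the almost sure limit of the averages over large squares.

\begin{theorem}
Let $0<k<\infty$ and $\delta<\delta_0$. Then \eqref{main1} holds if $k<1$, and \eqref{main2} holds if $k>1$. Moreover $\Dcal(X)>0$, unless $X$ is almost surely congruent to the hexagonal lattice.
\end{theorem}
\pf
Bourgeat and Piatnitski \cite{BP} proved that, for a uniformly elliptic stationary ergodic coefficient, the effective matrix of its periodic extension from $(0,n)^2$ converges almost surely to $\sigma^*$ as $n\to\infty$. Let $X_n$ be the periodic packing generated by the disks contained in this square. Its coefficient differs from that periodic extension on a set of relative measure $O(1/n)$. By Meyers' estimate \cite{Mey}, the gradients of the minimizers in \eqref{eff} have bounded $L^{p_0}$ means for some $p_0>2$, uniformly in $n$. Using the minimizer for each coefficient as a trial function for the other, we find $\sigma^*(X_n,k)\to\sigma^*$.

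By the ergodic theorem, the area fraction of $X_n$ converges to that of $X$. Likewise $\Dcal(X_n)\to\Dcal(X)$, because the contribution of a center is bounded, depends continuously on $\ell$, and involves only the points within distance $\ell+1$. A bi-Lipschitz change of variables shows that $\sh$ is continuous in $\ep>0$. We now apply Theorem \ref{thm1} or Theorem \ref{thm2} to $X_n$ and let $n\to\infty$.

If $\Dcal(X)=0$, then by stationarity the contribution of every center vanishes almost surely, and $X$ is hexagonal.
\qed

\end{document}
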